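\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\ts}{\vspace{\baselineskip}\noindent{\bf Proof.}$\;\;$}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\RR}{{\bf R}}
\newcommand{\CC}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\LL}{{\bf L}}
\newcommand{\ccD}{{\mathcal D}}
\newcommand{\ccF}{{\mathcal F}}
\newcommand{\ccO}{{\mathcal O}}
\newcommand{\ccT}{{\mathcal T}}
\newcommand{\gog}{{\mathfrak g}}

\title{Weil classes of arbitrary dimension and discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be $\QQ(\sqrt{-3})$ or $\QQ(i)$. In every dimension $2n\geq 4$ and for every discriminant, we construct $2n$-dimensional families of abelian varieties of Weil type for $K$ whose Weil classes are algebraic and whose very general member has Hodge group $SU(n,n)$. These members are dense in the moduli space, and the Hodge conjecture holds for all their powers. For any imaginary quadratic field, we also show that the generic abelian variety of split Weil type is conjugate to the Prym variety of a rank one local system of infinite order.
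\end{abstract}

\maketitle

\section*{Introduction}
An abelian variety of Weil type of dimension $2n$ has an action of an imaginary quadratic field $K$ and a plane of exceptional Hodge classes, the Weil classes. Such varieties come in families of dimension $n^2$. Up to isogeny, a family is determined by $K$, by $n$ and by a discriminant, which takes infinitely many values. The family with trivial discriminant is called split. The Picard modular fourfold of van Geemen and Koike \cite{GK} is a model of the split family with $K=\QQ(\sqrt{-3})$ and $n=2$. The main reason for studying these families is the question whether the Weil classes are algebraic.

Schoen \cite{S1} found cycles on Prym varieties of cyclic covers of curves. His method settles all fourfolds and the split sixfolds for $\QQ(\sqrt{-3})$ and $\QQ(i)$ (\cite{S2}, \cite{Ko}). Markman \cite{Ma} proved the same for every $K$. A proof for split eightfolds was announced in \cite{O1} and then withdrawn. The Hodge conjecture for abelian varieties of CM type was obtained recently (\cite{O2}, see \cite{Mi}).

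At the other extreme from the CM points are the Hodge generic points of a family, where the Hodge group is the full special unitary group. Schoen's Prym varieties exist in all dimensions, but in each dimension they have only finitely many discriminants. For $n\geq 3$ and the remaining discriminants, we know of no Hodge generic example in the literature for which the conjecture holds.

Our main result, Theorem \ref{main}, gives such examples for $K=\QQ(\sqrt{-3})$ and $K=\QQ(i)$, for all $n\geq 2$ and all discriminants. They are the very general points of subvarieties of dimension at least $2n$, whose union is dense in the family. The Hodge conjecture holds for all their powers.

We start from cyclic covers of curves of genus $n$ with three branch points, and we require the Prym variety to have an elliptic factor. The complementary factor is of Weil type, and its discriminant can be prescribed. The cycles come from Schoen's argument, and the idea of changing the discriminant by splitting off a factor is also his \cite{S2}. The deformation argument which produces the factor is of the kind used in \cite{CP}. The new point is that the complement is Hodge generic. We prove this, uniformly in the discriminant, by comparing two configurations of $2n$ points in $\PP^{n-1}$.

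This falls short of the Hodge conjecture for the very general member of a family, since $2n<n^2$ for $n\geq3$. In the last section we show that, for any $K$, the lack of parameters disappears if Schoen's construction is carried out with a character of infinite order. The resulting cycle has twisted coefficients, however, and we do not obtain from it an algebraic cycle on the abelian variety.

\section{Abelian varieties of Weil type}

\subsection{The families}\label{fam}
We refer to \cite{vG} for the following facts. Let $K\subset\CC$ be an imaginary quadratic field. Let $A$ be a polarized abelian variety with an embedding $K\subset End_\QQ(A)$ such that the Rosati involution induces complex conjugation on $K$. Then $V=H^1(A,\QQ)$ is a $K$-vector space and
$$
H^1(A,\CC)\,=\,V_\CC\oplus\overline{V_\CC},\qquad V_\CC\,:=\,V\otimes_K\CC~.
$$
The polarization defines a Hermitian form $h$ on $V$. It is positive on $F:=V_\CC\cap H^{1,0}$ and negative on $F^\perp=V_\CC\cap H^{0,1}$. One says that $A$ is of Weil type if $h$ has signature $(n,n)$. Its discriminant is then the class of $(-1)^n\det h$ in $\QQ_{>0}/Nm(K^\times)$. By Landherr's theorem, a Hermitian form over $K$ is determined by its signature and its determinant modulo norms.

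Conversely, let $(V,h)$ have signature $(n,n)$, and let $\ccD$ be the domain of positive $n$-planes in $V_\CC$. Choose a lattice in $V$ and a torsion free congruence subgroup $\Gamma\subset SU(V,h)$ which preserves it. Then $S=\Gamma\backslash\ccD$ is a quasi projective variety of dimension $n^2$, and it carries a family of abelian varieties of Weil type. We call $S$ a Weil family for $(V,h)$.

The Hodge group of each member is contained in $SU(V,h)$. A member is Hodge generic if equality holds. If an irreducible subvariety of $S$ has a Hodge generic point, then its very general point is Hodge generic.

\subsection{The Weil classes}\label{weil}
The space of Weil classes is the plane $W_K\subset H^{2n}(A,\QQ)$ with complexification
$$
\textstyle\bigwedge^{2n}V_\CC\,\oplus\,\bigwedge^{2n}\overline{V_\CC}~.
$$
We write $w$ for a generator of the first summand. The components of the relative Hilbert scheme are proper over $S$. Hence the set $S^{alg}$ of points where $W_K$ is algebraic is a countable union of closed algebraic subvarieties of $S$.

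The next lemma is well known.

\subsection{Lemma}\label{basic}
Let $A$ be of Weil type and of dimension $2n$.
\begin{enumerate}
\item If $\int_Zw\neq0$ for some $n$-cycle $Z$ on $A$, then $W_K$ is algebraic.
\item If $W_K$ is algebraic and $A$ is Hodge generic, then the Hodge conjecture holds for all powers of $A$.
\end{enumerate}

\ts
Choose $a\in K\cap End(A)$ such that $a/\bar a$ has infinite order. The eigenvalues $a^i\bar a^{2n-i}$ of $a^*$ on $H^{2n}(A)$ are distinct, so the projection onto $W_K$ is a rational polynomial in $a^*$. The class of $Z$ has a nonzero projection, because $w$ pairs trivially with all eigenspaces except that of $\bar w$. This projection and its image under $a^*$ span $W_K$, since $a^{2n}\notin\QQ$.

For the second item, the Hodge classes on $A^k$ span the $SL(V_\CC)$-invariants in the exterior algebra on $(V_\CC\oplus V_\CC^*)^{\oplus k}$. These invariants are generated by contractions and determinants. The contractions have degree two, so they are combinations of divisor classes. Let $p_i:A^k\rightarrow A$ be the projections. The determinants are the coefficients of the polynomial map
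$$
\ZZ^k\,\longrightarrow\,H^{2n}(A^k,\CC),\qquad t\,\longmapsto\,(t_1p_1+\ldots+t_kp_k)^*w~,
$$
together with their conjugates. Thus they are combinations of algebraic classes.
\qed

\section{Cyclic covers and algebraic cycles}

\subsection{Symmetric products}\label{sym}
Let $C$ be a smooth projective curve of genus $g$, with canonical bundle $K_C$. We use additive notation for line bundles. Let $B\subset C$ consist of $r\geq3$ points and put $U=C-B$. Let $\LL$ be a complex local system of rank one on $U$, with nontrivial monodromy around each point of $B$. Its cohomology is concentrated in degree one, and
$$
H^1_c(U,\LL)\,=\,H^1(U,\LL)\qquad\mbox{has dimension}\quad N\,:=\,2g-2+r~.
$$
The local system $\LL^{\boxtimes N}$ descends to a local system $\LL^{(N)}$ on the symmetric product $U^{(N)}$. By the K\"unneth formula,
$$
\textstyle H^N_c(U^{(N)},\LL^{(N)})\,=\,\bigwedge^NH^1(U,\LL)~.
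$$

Let $W\subset U^{(N)}$ be the variety of divisors of those sections of $K_C+B$ whose residues $y_1,\ldots,y_r$ are all nonzero. Taking residues makes $W$ an affine bundle of rank $g$ over
$$
\Phi\,:=\,\{\,(y_1:\ldots:y_r)\in\PP^{r-1}\,:\;y_1+\ldots+y_r=0,\quad y_1\cdots y_r\neq0\,\}~.
$$
The following proposition is the basis of \cite{S1}. Its proof is the one Deligne used for the product formula in rank one, and we include it in the form we need.

\subsection{Proposition}\label{det}
The restriction of $\LL^{(N)}$ to $W$ is the pull-back of a local system $\LL_\Phi$ on $\Phi$. The monodromies of $\LL_\Phi$ around the hyperplanes $y_j=0$ are those of $\LL$ around the points of $B$, up to a simultaneous inversion. Restriction and integration along the fibers give isomorphisms
$$
H^N_c(U^{(N)},\LL^{(N)})\,\cong\,H^N_c(W,\LL^{(N)})\,\cong\,H^{r-2}_c(\Phi,\LL_\Phi)~.
$$

\ts
Let $J$ be the variety of isomorphism classes of pairs $(\Lambda,\tau)$, where $\Lambda$ is a line bundle of degree $N$ and $\tau$ trivializes $\Lambda$ along $B$. It is a torsor under the generalized Jacobian, so $H_1(J,\ZZ)=H_1(U,\ZZ)$. Thus $\LL^{(N)}$ is the pull-back of a local system $\LL_J$ along the Abel map
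$$
U^{(N)}\,\longrightarrow\,J,\qquad D\,\longmapsto\,(\ocO(D),1|_B)~.
$$
The pairs with $\Lambda=K_C+B$ form a torus $T=(\CC^\times)^r/\CC^\times$, whose coordinates are the residues. Its coordinate loops correspond to the loops around the points of $B$. The preimage of $T$ is $W$, and we let $\LL_\Phi$ be the restriction of $\LL_J$ to $\Phi\subset T$.

A nontrivial local system of rank one on a connected commutative Lie group has no cohomology, with or without supports. Hence $H^*_c(J,\LL_J)$ and $H_c^*(T,\LL_J)$ vanish, and so does $H^*_c(J-T,\LL_J)$.

The fiber of the Abel map over $(\Lambda,\tau)$ consists of the sections of $\Lambda$ which restrict to $\tau$. The bundle $\Lambda-B$ has degree $2g-2$, so $H^1(\Lambda-B)=0$ away from $T$. Therefore $U^{(N)}-W$ is an affine bundle over $J-T$, and its cohomology with compact supports is zero. This gives the first isomorphism. The second holds because $N-2g=r-2$.
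\qed

\subsection{The covers}\label{covers}
Until the end of Section \ref{secmain}, we fix $n\geq2$ and one of the following two sets of data:
$$
\begin{array}{lll}
K=\QQ(\sqrt{-3}),\quad&m=3,\quad&(\mu_1,\mu_2,\mu_3)=(1/3,1/3,1/3),\\
K=\QQ(i),&m=4,&(\mu_1,\mu_2,\mu_3)=(1/4,1/4,1/2).
\end{array}
$$
Let $C$ have genus $n$ and let $B=\{b_1,b_2,b_3\}$. As $\sum\mu_j=1$, there is a character of order $m$ of $\pi_1(U)$ with local monodromies $e^{2\pi i\mu_j}$. Let $X\rightarrow C$ be the cyclic cover which it defines.

Let $V\subset H^1(X,\QQ)$ be the part on which a generator of the covering group has the primitive $m$-th roots of unity as eigenvalues. It is a polarized Hodge structure with an action of $K$, so it has a Hermitian form $h$. We have $V_\CC=H^1(U,\LL)$ for a local system $\LL$ as in Section \ref{sym}, and $\dim_KV=2n+1$.

We choose the action of $K$ so that the holomorphic forms in $V_\CC$ are holomorphic multiples of $z^{\mu_j-1}dz$ near $b_j$. Those in $\overline{V_\CC}$ are then holomorphic multiples of $z^{-\mu_j}dz$. These two kinds of forms are the sections of line bundles $L$ and $M$ on $C$, with
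$$
\textstyle mL=mK_C+\sum m(1-\mu_j)b_j,\qquad mM=mK_C+\sum m\mu_jb_j~,
$$
and $L+M=2K_C+B$. The degrees of $L$ and $M$ are $2n$ and $2n-1$. Hence
$$
F\,=\,H^0(L),\qquad F^\perp\,\cong\,V_\CC/F\,=\,H^0(M)^*
$$
have dimensions $n+1$ and $n$.

Suppose now that a nonzero vector $v\in V$ lies in $F$. Then $Kv$ is a Hodge substructure. Its orthogonal complement $v^\perp$ has signature $(n,n)$, so $v^\perp=H^1(A,\QQ)$ for an abelian variety $A$ of Weil type.

\subsection{Proposition}\label{alg}
The Weil classes of $A$ are algebraic.

\ts
We have $Kv=H^1(E,\QQ)$ for an elliptic curve $E$ with complex multiplication by $K$. There are morphisms $f:X\rightarrow E$ and $a:X\rightarrow A$ which induce multiples of the inclusions into $H^1(X,\QQ)$. Let $u_0$ span $H^{1,0}(E)$, and let $u_1,\ldots,u_{2n}$ be a basis of $(v^\perp)_\CC\subset H^1(A,\CC)$. The classes $\eta_0=f^*u_0$ and $\eta_i=a^*u_i$ form a basis of $V_\CC$.

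Here $\Phi$ is a line minus three points. The cyclic cover which trivializes $\LL_\Phi$ has ramification indices $(3,3,3)$ or $(4,4,2)$. So its completion $E'$ is again an elliptic curve with complex multiplication by $K$. By Proposition \ref{det} and Poincar\'e duality, the restriction of $\eta_0\wedge\ldots\wedge\eta_{2n}$ to $W$ pairs nontrivially with the pull-back of a generator $u'$ of the line $H^1(\Phi,\LL_\Phi^{-1})\subset H^1(E',\CC)$.

Take a component of $X^{2n+1}\times_{C^{(2n+1)}}W\times_\Phi E'$ which dominates $W$, and let $\widetilde W$ be a desingularization of its closure in $X^{2n+1}\times E'$. It has dimension $n+1$, and it comes with morphisms $x_0,\ldots,x_{2n}$ to $X$ and $\psi$ to $E'$. We may represent the $\eta_i$ by forms with compact support over $U$. Pulling back the pairing on $W$, we get
$$
\int_{\widetilde W}\;\sum_{\sigma}\mbox{sgn}(\sigma)\;x_0^*\eta_{\sigma(0)}\wedge\ldots\wedge x_{2n}^*\eta_{\sigma(2n)}\wedge\psi^*u'\;\neq\;0~,
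$$
where $\sigma$ runs over the permutations of $\{0,\ldots,2n\}$.

Group the terms according to the position of $\eta_0$. One of the groups has a nonzero integral. After renumbering the $x_i$, we thus have
$$
\int_{\widetilde W}\,(ax_1,\ldots,ax_{2n})^*\delta\,\wedge\,(fx_0,\psi)^*(u_0\boxtimes u')\;\neq\;0~,
$$
where $\delta:=\sum\mbox{sgn}(\sigma)\,u_{\sigma(1)}\boxtimes\ldots\boxtimes u_{\sigma(2n)}\in H^{2n}(A^{2n},\CC)$.

The class $\delta$ has type $(n,n)$, so only the $(1,1)$-part of $u_0\boxtimes u'$ contributes. The surface $E\times E'$ has Picard number four, so this part is a complex linear combination of divisor classes. Pulling back a suitable divisor to $\widetilde W$ and pushing it forward, we obtain an $n$-cycle $Z$ on $A^{2n}$ with $\int_Z\delta\neq0$.

Finally, $\delta$ is the coefficient of $t_1\cdots t_{2n}$ in $(\sum t_ip_i)^*w$, where $w=u_1\wedge\ldots\wedge u_{2n}$. So for some integers $t_i$, the image of $Z$ under $\sum t_ip_i$ pairs nontrivially with $w$. We conclude by Lemma \ref{basic}.
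\qed

\section{Two configurations of points}

\subsection{Good pairs}\label{good}
Let $\omega$ be a nonzero section of $L$, with divisor $D$. We say that the pair $(X,\omega)$ is good if:
\begin{enumerate}
\item neither $L-M$ nor $M-K_C$ is effective;
\item $D$ consists of distinct points $q_1,\ldots,q_{2n}$, and any $n$ of them impose independent conditions both on $H^0(L)$ and on $H^0(M)$.
\end{enumerate}
These conditions are open. For a good pair, evaluation at $q_i$ defines vectors, unique up to scalars,
$$
e_i\,\in\,(H^0(L)/\CC\omega)^*,\qquad f_i\,\in\,H^0(M)^*~.
$$
Both spaces have dimension $n$. Any $n$ of the $e_i$ are independent, and so are any $n$ of the $f_i$. We will show that these two configurations are not projectively equivalent.

We use the general position theorem (\cite[III.1]{ACGH}). It says that a general hyperplane section of an irreducible nondegenerate curve in $\PP^s$, $s\geq2$, consists of distinct smooth points, any $s$ of which are independent.

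\subsection{Lemma}\label{exist}
Good pairs exist.

\ts
Fix $C$ and let $B$ vary. For $m=3$, both $m(L-M)$ and $m(M-K_C)$ are equal to $b_1+b_2+b_3$. For $m=4$ they are $2b_1+2b_2$ and $b_1+b_2+2b_3$. Since $n\geq2$, each of these classes moves in a subvariety of dimension at least two of $Pic^m(C)$, whereas the classes $mq$ with $q\in C$ form a curve. As $L-M$ and $M-K_C$ have degree one, the first condition holds for general $B$.

The system $|L|$ has no base points. It maps $C$ birationally to a curve in $\PP^n$, unless $C$ is hyperelliptic and $L=ng^1_2$. This exception does not occur for general $B$, because $mL$ varies with $B$. So a general $D\in|L|$ is reduced, and any $n$ of its points impose independent conditions on $H^0(L)$. In particular, any $n$ of its points determine $D$.

The $n$-tuples which fail to impose independent conditions on $H^0(M)$ form a proper closed subset of $C^n$. Since $\dim|L|=n$, a general $D$ contains no such tuple.
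\qed

\subsection{Lemma}\label{mult}
Let $\Lambda$ be a line bundle of degree $2n-1$ on $C$ such that $\Lambda-K_C$ is not effective. Then the multiplication map
$$
H^0(K_C)\otimes H^0(\Lambda)\,\longrightarrow\,H^0(K_C+\Lambda)
$$
is surjective.

\ts
We have $h^0(\Lambda)=n$. The hypothesis gives $h^1(\Lambda-q)=0$ for all $q\in C$, so $|\Lambda|$ has no base points. For $n\geq3$ the map to $\PP^{n-1}$ is birational onto its image: its degree divides $2n-1$ and is at most $(2n-1)/(n-1)<3$.

Let $Q$ be a sum of $n-2$ general points. Then $|\Lambda-Q|$ is a pencil with $h^1(\Lambda-Q)=0$. It has no base points; for $n\geq3$ this follows from the general position theorem. By the base point free pencil trick, the kernel of
$$
H^0(K_C)\otimes H^0(\Lambda-Q)\,\longrightarrow\,H^0(K_C+\Lambda-Q)
$$
is $H^0(K_C-\Lambda+Q)=0$. Both sides have dimension $2n$. So every section of $K_C+\Lambda$ which vanishes on $Q$ is a sum of products. Products also take arbitrary values on $Q$, since sections of $\Lambda$ do and $|K_C|$ has no base points.
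\qed

\subsection{Lemma}\label{ext}
Let $D$ be a reduced divisor on $C$ and let $L_1,L_2$ be line bundles such that
$$
H^0(L_1)\otimes H^0(K_C-L_2+D)\,\longrightarrow\,H^0(K_C+L_1-L_2+D)
$$
is surjective. Let $\lambda:L_1|_D\rightarrow L_2|_D$ be a homomorphism which maps $H^0(L_1)|_D$ into $H^0(L_2)|_D$. Then $\lambda$ extends to a homomorphism $L_1\rightarrow L_2$.

\ts
By Serre duality, $\lambda$ extends if and only if $\sum_{q\in D}\mbox{res}_q(\lambda\beta)=0$ for all $\beta\in H^0(K_C+L_1-L_2+D)$. We may assume that $\beta=s_1\gamma$, with $s_1\in H^0(L_1)$ and $\gamma\in H^0(K_C-L_2+D)$. Choose $s_2\in H^0(L_2)$ which agrees with $\lambda s_1$ on $D$. The sum is then the sum of all residues of the meromorphic form $s_2\gamma$, which is zero.
\qed

\subsection{Proposition}\label{config}
Let $(X,\omega)$ be a good pair.
\begin{enumerate}
\item No linear isomorphism $(H^0(L)/\CC\omega)^*\rightarrow H^0(M)^*$ maps each $e_i$ to a multiple of $f_i$.
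\item The $2n$ tensors $e_i\otimes f_i$ are linearly independent.
\end{enumerate}

\ts
Suppose there is such an isomorphism. The factors of proportionality define an isomorphism $\lambda:M|_D\rightarrow L|_D$. Transposing, we see that $\lambda$ maps $H^0(M)|_D$ into $H^0(L)|_D$. We apply Lemma \ref{ext} with $L_1=M$ and $L_2=L$. Its hypothesis holds by Lemma \ref{mult} with $\Lambda=M$, because $D\in|L|$. It follows that $L-M$ is effective, a contradiction.

Next suppose that $\sum_{i\in I}c_i\,e_i\otimes f_i=0$, with $I$ nonempty and all $c_i\neq0$. Restrict $H^0(L)$ and $H^0(M)$ to the points $q_i$ with $i\in I$. This gives two subspaces of $\CC^I$, each of dimension $\min(n,|I|)$, which are orthogonal for a perfect pairing. Hence $|I|=2n$. The relation can then be written as
$$
\sum_i\mbox{res}_{q_i}\big(\lambda^{-1}(s')\,s/\omega\big)\,=\,0\qquad(s\in H^0(L),\;s'\in H^0(M))~,
$$
for an isomorphism $\lambda:K_C|_D\rightarrow M|_D$.

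By the residue theorem, $H^0(K_C)|_D$ is orthogonal to $H^0(L)|_D$ for this residue pairing. Both have dimension $n$, so $H^0(K_C)|_D$ is the full orthogonal space. Therefore $\lambda$ maps $H^0(K_C)|_D$ onto $H^0(M)|_D$. We apply Lemma \ref{ext} with $L_1=K_C$ and $L_2=M$. Its hypothesis holds by Lemma \ref{mult} with $\Lambda=K_C+L-M$. It follows that $M-K_C$ is effective, which is again a contradiction.
\qed

\section{Hodge generic members with algebraic Weil classes}\label{secmain}

\subsection{Theorem}\label{main}
Let $K$ be $\QQ(\sqrt{-3})$ or $\QQ(i)$, let $n\geq2$, and let $S$ be a Weil family of abelian $2n$-folds for $K$, of any discriminant. There are irreducible closed subvarieties of $S$, of dimension at least $2n$ and with dense union in the complex topology, such that:
\begin{enumerate}
\item the Weil classes are algebraic at each of their points;
\item their very general points are Hodge generic, and the Hodge conjecture holds for all powers of the corresponding abelian varieties.
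\end{enumerate}

\ts
Let $\ccT$ be the Teichm\"uller space of curves of genus $n$ with three marked points. It has dimension $3n$, and its cotangent space at $(C,B)$ is
$$
H^0(2K_C+B)\,=\,H^0(L+M)~.
$$
We fix the topological type of a cover which occurs in a good pair. The covers $X_t$, $t\in\ccT$, then define a holomorphic family of subspaces $F_t$ of one space $V_\CC$. The derivative of the period map,
$$
T_t\ccT\,\longrightarrow\,Hom(F_t,V_\CC/F_t)\,=\,(H^0(L)\otimes H^0(M))^*~,
$$
is the transpose of multiplication. This is the invariant part of the usual formula for the curve $X_t$.

We first find the elliptic factor. Consider
$$
\pi:\,\ccF\,:=\,\{(t,\omega):\;0\neq\omega\in F_t\}\,\longrightarrow\,V_\CC,\qquad(t,\omega)\,\longmapsto\,\omega~.
$$
The image of $d\pi$ contains $F_t$. Modulo $F_t$, the map $d\pi$ is the transpose of multiplication by $\omega$ from $H^0(M)$ to $H^0(L+M)$, which is injective. Thus $\pi$ is a submersion. By Lemma \ref{exist}, the image of the set of good pairs is a nonempty open set $\Omega\subset V_\CC$. It consists of positive vectors.

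Let $(V_0,h_0)$ be the Hermitian space of $S$. By Landherr's theorem, $V$ is the orthogonal sum of $V_0$ and a positive line $Kv_0$. The group $\CC^\times U(V_\CC,h)$ is transitive on the positive vectors, and its subgroup $K^\times U(V,h)$ is dense by real approximation. Hence there is a vector $v\in V\cap\Omega$ with
$$
V'\,:=\,v^\perp\,\cong\,V_0~.
$$

Let $Y\subset\ccT$ be a small ball in the fiber $\pi^{-1}(v)$ which consists of good pairs. It has dimension $2n$, and its tangent space at a point is the annihilator of $\omega H^0(M)$, where $\omega$ is the form with class $v$. Each $t\in Y$ defines an abelian variety $A_t$ of Weil type, with $H^1(A_t,\QQ)=V'$ and period point
$$
F'_t\,=\,F_t\cap V'_\CC\,\cong\,H^0(L)/\CC\omega~.
$$
By Proposition \ref{alg}, the Weil classes of $A_t$ are algebraic.

Evaluation at the zero $q_i$ of $\omega$ is a linear form on $H^0(L+M)$ which vanishes on $\omega H^0(M)$, so it is tangent to $Y$. The derivative of $t\mapsto F'_t$ sends it to
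$$
\xi_i\,:=\,e_i\otimes f_i\,\in\,Hom(F'_t,F_t^\perp)~.
$$
By Proposition \ref{config}(2), the period map of the $A_t$ is an immersion on $Y$.

Now we determine the Hodge group $G$ of $A_t$ for a very general $t\in Y$. Let $\gog\subset\mathfrak{sl}(V'_\CC)$ be its complex Lie algebra. The Hodge tensors of $A_t$ remain Hodge on all of $Y$. So for every $y\in Y$, the algebra $\gog$ contains the operator $H_y$ which is $1$ on $F'_y$ and $-1$ on $F_y^\perp$. It therefore contains the derivatives of $H_y$ at $t$, and their components in the eigenspaces of $\mbox{ad}(H_t)$. The component in $Hom(F'_t,F_t^\perp)$ is twice the derivative of the period map. Hence all $\xi_i$ lie in $\gog$.

We claim that $\gog$ acts irreducibly. An invariant subspace $P$ is stable under $H_t$, so $h$ is nondegenerate on it. As $G(\RR)$ preserves $h$, we get an invariant decomposition $V'_\CC=P\oplus P^\perp$. Each $\xi_i$ has rank one, so it vanishes on one summand and has its image in the other. Thus the $e_i$ lie in the union of two complementary subspaces of $(F'_t)^*$, the duals of $P\cap F'_t$ and $P^\perp\cap F'_t$.

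A subspace of dimension $d<n$ contains at most $d$ of the $2n$ vectors $e_i$. So one of these two subspaces is the whole space, say $F'_t\subset P$. Then $P$ contains all the $f_i$, which span $F_t^\perp$. Hence $P=V'_\CC$, which proves the claim.

An irreducible subalgebra of $\mathfrak{sl}(V'_\CC)$ is semisimple. If it contains a nilpotent element of rank one, it is either $\mathfrak{sl}(V'_\CC)$ or the Lie algebra of a symplectic form (\cite[Theorem 1.5]{Ka}).

Suppose that $\gog$ preserves a symplectic form $\langle\,,\rangle$. Since $H_t\in\gog$, the subspaces $F'_t$ and $F_t^\perp$ are isotropic and in duality. An element of rank one of $\gog$ has the form $z\mapsto c\langle z,f\rangle f$. For $\xi_i$ this says that $e_i$ is proportional to $\langle\,\cdot\,,f_i\rangle$, for all $i$. That contradicts Proposition \ref{config}(1). Therefore $G=SU(V',h)$.

An isometry $V'\cong V_0$ now gives an immersion $Y\rightarrow S$. Its image lies in $S^{alg}$, and its very general point is Hodge generic. By Section \ref{weil} and Baire's theorem, an open part of $Y$ maps into one irreducible closed subvariety of $S$ contained in $S^{alg}$. This subvariety has dimension at least $2n$ and has a Hodge generic point. By Lemma \ref{basic} it has the two required properties.

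We may compose the isometry with any element of $U(V_0,h_0)$. The orbits of this group are dense in $\ccD$, so the subvarieties obtained in this way have dense union.
\qed

\subsection{Remark}
The curves $X_t$ with $t\in Y$ are equivariant covers of the elliptic curve $E$, and $\omega$ is the pull-back of a holomorphic form on $E$. The discriminant of $A_t$ is governed by $h(v,v)$, that is, by the degree of the cover. The genus of $X_t$ does not depend on this degree, and this is why one argument reaches all discriminants. For $n=2$ the subvarieties are equal to $S$, and one recovers the results of \cite{S2} and \cite{Ko} on fourfolds.

\section{Characters of infinite order}

\subsection{Prym varieties for an arbitrary field}\label{inf}
Now let $K$ be any imaginary quadratic field. In general $K$ has no roots of unity other than $\pm1$, but it always has an element $\alpha$ of infinite order with $\alpha\bar\alpha=1$. Let $B=\{b_0,\ldots,b_{2n+1}\}\subset\PP^1$. Let $\LL_K$ be the $K$-local system of rank one on $U=\PP^1-B$ with monodromies
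$$
(\alpha_0,\ldots,\alpha_{2n+1})\,=\,(\underbrace{\alpha,\ldots,\alpha}_n,\,\alpha^2,\,\underbrace{\alpha^{-1},\ldots,\alpha^{-1}}_n,\,\alpha^{-2})~.
$$
We put $V=H^1(U,\LL_K)$ and $\LL=\LL_K\otimes_K\CC$.

We recall some facts on unitary local systems of rank one (see \cite{DM}). The cup product defines a nondegenerate Hermitian form $h$ on $V$. The square integrable holomorphic forms span a maximal positive subspace $F\subset V_\CC$, which depends holomorphically on $B$.

Consecutive arcs $I_j$ from $b_{j-1}$ to $b_j$, for $1\leq j\leq2n$, give a basis of $V$ with $h(I_j,I_{j+1})\neq0$. The span of $I_1,\ldots,I_j$ is nondegenerate, because $\alpha_0\cdots\alpha_j\neq1$. The full twist about $I_j$ acts as the complex reflection in $I_j$ with eigenvalue $(\alpha_{j-1}\alpha_j)^{\pm1}$. Finally, $n$ disjoint arcs which join the points with monodromy $\alpha$ to those with monodromy $\alpha^{-1}$ span an isotropic subspace of dimension $n$.

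Thus $(V,h)$ is split, and $F$ defines a member of the split Weil family $S$. We call it a Prym variety of $\LL_K$. The family $S$ is defined over $\overline\QQ$. A point of $S$ is called generic if it lies on no proper subvariety defined over $\overline\QQ$.

\subsection{Proposition}\label{dense}
\begin{enumerate}
\item Every generic member of $S$ is conjugate, under $Aut(\CC/\overline\QQ)$, to a Prym variety of $\LL_K$ for some $B$.
\item For every $B$ there is a closed subvariety $Z\subset U^{(2n)}$ of dimension $n$, on which $\LL^{(2n)}$ is trivial, such that integration over $Z$ is nonzero on the line $\bigwedge^{2n}V_\CC$.
\end{enumerate}

\ts
Let $\gog\subset\mathfrak{gl}(V_\CC)$ be the complexified Lie algebra of the closure of the monodromy group of the pure braid group in $U(V_\CC,h)$. Each $\alpha_{j-1}\alpha_j$ has infinite order, so $\gog$ contains the orthogonal projection $\pi_j$ onto $I_j$.

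Let $P_j$ be the span of $I_1,\ldots,I_j$. We show by induction that $\gog\supset\mathfrak{gl}(P_j)$, the case $j=1$ being clear. Write $P_{j+1}=P_j\oplus R$, with $R$ a line orthogonal to $P_j$. Both components of $I_{j+1}$ are nonzero. Decomposing $\pi_{j+1}$ under the adjoint action of the identity of $P_j$, we find in $\gog$ nonzero elements of $Hom(R,P_j)$ and of $Hom(P_j,R)$. Together with $\mathfrak{gl}(P_j)$, these generate $\mathfrak{gl}(P_{j+1})$.

So the monodromy group is dense in $U(V_\CC,h)$. Hence the period map, from the universal cover of the configuration space to $\ccD$, has dense image. The preimage of a proper subvariety of $S$ is therefore a proper analytic subset. Only countably many subvarieties are defined over $\overline\QQ$, so a very general configuration gives a generic point of $S$. Any two generic points are conjugate, and the first item follows.

For the second item we use Section \ref{sym}. Here $g=0$, so $U^{(2n)}=W=\Phi$. Arrange the residues in pairs $(y_j,y'_j)$, $0\leq j\leq n$, with inverse monodromies, and put $u_j=-y_j/y'_j$. Then $\LL_\Phi$ is pulled back from a local system on the torus $T$ with coordinates $u_j$, which is nontrivial on each factor. The variety $\Phi$ is the open subset $\prod y'_j\neq0$ of
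$$
\textstyle\Psi\,:=\,\{\,(u,y')\in T\times\PP^n\,:\;\sum(1-u_j)y'_j=0\,\}~.
$$
On a stratum where $y'_j=0$, the coordinate $u_j$ is free, so the stratum has no twisted cohomology. Hence $\Phi$ and $\Psi$ have the same twisted cohomology with compact supports.

The complement of $\{1\}\times\PP^n$ in $\Psi$ is a $\PP^{n-1}$-bundle over $T-\{1\}$. The twisted cohomology of $T-\{1\}$ with compact supports lies in degree one, so that of the bundle vanishes in degrees at least $2n$. Therefore restriction gives an isomorphism
$$
H^{2n}_c(\Phi,\LL_\Phi)\,\cong\,H^{2n}(\{1\}\times\PP^n,\CC)~,
$$
and we take $Z=\Phi\cap(\{1\}\times\PP^n)$.
\qed

\subsection{Remark}
For a character of finite order, $Z$ is Schoen's cycle, and it lifts to an algebraic cycle on a power of the covering curve. For the character of Section \ref{inf} the covering is infinite, and the lift is not algebraic. Thus Proposition \ref{dense} does not prove that the Weil classes are algebraic. It does show, by conjugation and specialization, that the Weil classes are algebraic on all of $S$ as soon as they are algebraic on these Prym varieties, which depend on only $2n-1$ parameters.

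\end{document}
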